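\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand\Z{{\mathbb Z}}
\newcommand\C{{\mathbb C}}
\newcommand\adm{{\mathcal A}}
\newcommand\sol{{\mathcal S}}
\newcommand\curve{{\mathcal C}}
\newcommand\Pf{\Phi_{\mathrm f}}
\newcommand\Pv{\Phi_{\mathrm v}}
\newcommand\artanh{\operatorname{artanh}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title[The Green Function of Surface Groups]{Winding Numbers, and the Transcendence of the Green Function of Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Green function of the tessellation of the hyperbolic plane by $m$-gons, $d$ at each vertex, for all $d,m\ge8$. It is parametrized by the solutions of an explicit infinite system of equations, and the spectral radius is a critical value of this parametrization.

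By following the real solutions of the system beyond that critical point, we find infinitely many singularities of the Green function. It is therefore transcendental, and not even D-finite. This applies to every surface group of genus $g\ge2$ with its standard generators.
\end{abstract}
\maketitle

\section{Introduction: Groups}
Consider a group $\Gamma$ with a symmetric generating set of size $d$, and let $W_n$ count the words of length $n$ that represent the identity.

\begin{defn}
The \emph{Green function} of $\Gamma$ is $G(t)=\sum W_nt^n$. A power series is \emph{D-finite} if it satisfies a non-trivial linear differential equation with polynomial coefficients.
\end{defn}

The radius of convergence of $G$ is $1/(d\|M\|)$, where $M$ is the Markov operator of the simple random walk; $\|M\|$ is the \emph{spectral radius}. Algebraic series are D-finite.

The series $G$ is rational only for finite groups~\cite{kouksov}, and is algebraic for virtually free groups. It is not D-finite for amenable groups of superpolynomial growth~\cite{bm}, nor for specially built generating sets of a product of free groups~\cite{gp} and of a virtually nilpotent group~\cite{bodart}; see~\cite{aer} for a recent account. None of these negative results concerns a hyperbolic group.

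Our main result, Theorem~\ref{thm:main}, is stated for graphs. For groups it gives:

\begin{cor}\label{cor:main}
For every $g\ge2$, the Green function of
\[\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid[a_1,b_1]\cdots[a_g,b_g]\rangle,\]
with respect to the generators $a_i^{\pm1},b_i^{\pm1}$, is not D-finite. In particular it is transcendental, and the numbers $W_n$ satisfy no linear recurrence with polynomial coefficients.
\end{cor}

\subsection{Surface groups}
In the absence of a formula for $G$, work on $\Gamma_g$ has concentrated on estimates. For $g=2$, Laurent Bartholdi~\cite{cactus} proved $\|M\|\ge0.662418$ by minorizing $G$ with an algebraic series. S\'ebastien Gou\"ezel~\cite{gnum} raised this bound to $0.662772$, and Tatiana Nagnibeda~\cite{nagnibeda} showed $\|M\|\le0.662816$.

Gou\"ezel and Steven Lalley~\cite{gl} proved that $W_{2n}\sim Cn^{-3/2}(d\|M\|)^{2n}$, as in a free group. The Green function was expected to be transcendental~\cite{gllt}, but these asymptotics cannot detect it. The singularities we exhibit lie on other sheets of its Riemann surface.

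Theorem~\ref{thm:main} also describes $G$ and $\|M\|$ exactly. It does not decide whether the \emph{number} $\|M\|$ is algebraic, a question usually attributed to Peter Sarnak.

\subsection{Reduction to graphs}
Let $X_{d,m}$ be the graph of the regular tessellation whose faces are $m$-gons and whose vertices have degree $d$. The Cayley graph of $\Gamma_g$ is $X_{4g,4g}$. We shall not use the group structure. What matters is that the graph has rotations about faces, vertices and midpoints of edges.

Two tools are borrowed. Determinants twisted by a winding number, and the reality of their roots on an annulus, appear in work of Richard Kenyon~\cite{kenyon,kenyon2}. The method of following a real-analytic curve of solutions through its singular points, until it has met infinitely many special points, is due to Norman Dancer~\cite{dancer,dancer2}.

\section{Preliminaries: Graphs}
From now on $X=X_{d,m}$ with $d,m\ge8$, and $G$ counts by length the circuits at a vertex of $X$. Put
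\[\alpha=\frac2d,\quad\gamma=\frac2m,\quad\beta=1-\gamma,\qquad
\epsilon_j=(-1)^{j-1},\qquad
\lambda_j=\begin{cases}\beta&j\text{ odd},\\ \alpha&j\text{ even}.\end{cases}\]
Thus $\alpha,\gamma\le1/4$.

\begin{defn}
For a summable sequence $1>x_1>x_2>\dots>0$, set
\[f(w)=\prod_{j\ge1}(1+x_jw^{\epsilon_j}),\qquad T(w)=\frac{f(w)}{f(1/w)}.\]
The sequence is a \emph{positive solution} if there are $w_j\in(x_{j+1},x_j)$ with
\begin{equation}\tag{*}\label{eq:main}
T(w_j)=(-1)^jT(-w_j)=w_j^{\lambda_j}\qquad(j\ge1).
\end{equation}
\end{defn}

\subsection{Main result}
\begin{thm}\label{thm:main}
Let $d,m\ge8$.
\begin{enumerate}
\item Every small $x_1>0$ extends to exactly one positive solution, which depends analytically on $x_1$. The Green function is given parametrically by
\begin{equation}\label{eq:param}
tG(t)=\sum_{j\ge1}\frac{\epsilon_jx_j}{1-x_j^2},\qquad
G(t)=1+d\sum_{j\ge1}\frac{\epsilon_jx_j^2}{1-x_j^2}.
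\end{equation}
\item This arc continues analytically, through positive solutions, up to a first critical point of $t$. There $t=1/(d\|M\|)$.
\item Along the further analytic continuation of the arc, $G$ becomes infinite at non-zero real values $t_0,t_1,\dots$ of $t$, with $|t_k|\le Ce^{-ck}$ for some $C,c>0$. Consequently $G$ is not D-finite.
\end{enumerate}
\end{thm}

The idea is to count paths according to their winding around one face. The three rotations give three expressions for the count, and comparing them yields~\eqref{eq:main}. Beyond the critical point, roots of $f$ cross the unit circle. We show that they do so in groups of $1,2,3,\dots$ at a time, and that $G$ is infinite whenever the group is odd.

\subsection{Annuli}
Fix an edge $e$ from $o$ to $o'$, with the face $F$ on its left. Dividing by rotations about $F$, $o$ and $e$ gives four graphs in a punctured plane:
\[X_F=X/\Z_m,\quad X_o=(X\setminus o)/\Z_d,\quad X_e=(X\setminus e)/\Z_2,\quad X'_e=(X\setminus\{o,o'\})/\Z_2.\]
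In each of them, let $C_1$ bound the face containing the puncture, and let $C_{i+1}$ be the outer boundary of the union of the faces touching $C_i$. This is the usual decomposition of a tessellation in layers. The $C_i$ are disjoint cycles covering all vertices. Every other edge joins consecutive cycles, and each vertex has at most one inward edge.

If a layer has $n$ vertices and $k$ outward edges, the next has $n'=k(m-2)-n$ vertices and $n'(d-2)-k$ outward edges. The lengths $l_i$ of the $C_i$ therefore satisfy
\[l_{i+1}=\big((d-2)(m-2)-2\big)l_i-l_{i-1},\]
where $(l_0,l_1)$ is respectively $(-1,1)$, $(0,m-2)$, $(-1,m-1)$ and $(1,(d-1)(m-2)-1)$. In particular $l_{i+1}\ge2l_i$.

Write $L_{2i}=l_i(X_e)$ and $L_{2i+1}=l_i(X'_e)$. The differences $\Delta_j=L_{j+1}-2L_j$ obey the same recurrence in steps of two, with $0\le\Delta_0\le\Delta_2$ and $0\le\Delta_1\le\Delta_3$. Hence $L_{j+1}\ge2L_j$.

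Let $A_u$ be the adjacency operator of one of the four graphs, twisted so that a circuit of winding number $n$ has weight $u^n$.

\begin{lem}\label{lem:det}
Let $t>0$ be small, let $V$ be a finite set of vertices, and put $n_i=l_1+\dots+l_i$. Then
\[\det(1-tA_u|_V)=\Xi(V)\sum_{i\ge0}(-1)^ic_i(u+u^{-1})^i,\]
where $\Xi>0$, $1\le\Xi(V\setminus v)/\Xi(V)\le2$, $c_0=1$ and $0\le c_i\le(Ct)^{n_i}$. If $V$ contains $C_1,\dots,C_i$, then $c_i\ge t^{n_i}$.
\end{lem}
\begin{proof}
Expand the determinant over families of disjoint oriented simple cycles, and let $\Xi(V)$ be the sum over families of contractible ones. Then
\[\Xi(V)=\Xi(V\setminus v)-\sum_{p\ni v}t^{|p|}\,\Xi(V\setminus p).\]
For $t\le1/(4d)$ the bounds on $\Xi$ follow by induction on $V$, as in the Lov\'asz local lemma. An essential cycle has winding number $\pm1$. So $c_i$ is a sum over families of $i$ disjoint essential cycles, in which a family of total length $n$ has weight between $t^n$ and $(2t)^n$.

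By induction, the $i$th cycle of a family, counted from the inside, avoids $C_1,\dots,C_{i-1}$. Distinct edges of a layer have distinct outer faces, and each such face has an edge on the next layer. There are therefore $l_i$ edge-disjoint dual rays from the edges of $C_i$ to infinity. The $i$th cycle crosses them all, so its length is at least $l_i$.

For the same reason, an essential cycle of length $n$ meets a layer with $l_i\le n$, so there are at most $2nd^n$ such cycles. This gives the upper bound on $c_i$. The family $C_1,\dots,C_i$ gives the lower bound.
\end{proof}

We shall use twice a consequence of Rouch\'e's theorem. If a Laurent series has positive coefficients $c_i$, with $c_{i-1}c_{i+1}/c_i^2$ uniformly small, then each term dominates on some circle. Its zeros are then simple and negative, and are close to the ratios $-c_{i-1}/c_i$.

For $|u|=1$, let $g_F(u)$, $g_o(u)$ and $g_e(u)$ be the sums of $t^{|p|+1}u^{\operatorname{wind}(p)}$ over the circuits of $X_F$, $X_o$ and $X_e$ based at the image of $o'$. Apply Cramer's rule, and let $V$ exhaust the graph along a subsequence. Each $g$ becomes a ratio of entire functions of $u+u^{-1}$. In the denominator $c_i/c_{i-1}=t^{(1+o(1))l_i}$, uniformly in $i$ as $t\to0$. Therefore, for small $t$:
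\begin{equation}\label{eq:poles}
g_F,\ g_o,\ g_e\text{ are meromorphic on }\C^*,\text{ and all their poles are positive.}
\end{equation}

\section{A Formula: Winding numbers}
\begin{prop}\label{prop:formula}
For every small $t>0$ there is a positive solution satisfying~\eqref{eq:param}, with $x_j=t^{(1+o(1))L_j}$.
\end{prop}
\begin{proof}
\emph{The product.} Define
\begin{equation}\label{eq:T}
T(w)=\frac{1+w\,g_e(-w)}{1+w^{-1}g_e(-w)}.
\end{equation}
We have $g_e(-w)=tq_2(w)/q_1(w)$, where $q_1$ and $q_2$ are the series in $w+w^{-1}$, with positive coefficients, that Lemma~\ref{lem:det} provides for $X_e$ and $X'_e$. Thus $T=f(w)/f(1/w)$ with $f=q_1+twq_2$.

The coefficients of $w^i$ and $w^{-i}$ in $f$ are
\[t^{(1+o(1))(L_1+L_3+\dots+L_{2i-1})}\quad\text{and}\quad t^{(1+o(1))(L_2+L_4+\dots+L_{2i})}.\]
By the theorems of Rouch\'e and Hadamard, $f$ is a constant times $\prod(1+x_jw^{\epsilon_j})$, with $x_j$ as stated.

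\emph{The points $w_j$.} Put $y=w-w^{-1}$, and define entire functions by
\begin{equation}\label{eq:Phi}
f(w)f(-1/w)=\Phi(y)=\Pf(y^2)+y\Pv(y^2).
\end{equation}
Then $T(w)/T(-w)=\Phi(y)/\Phi(-y)$. This function of $y$ has real, simple, interlacing zeros and poles. It is therefore non-real off the real axis, and monotone between its poles. So each interval $(x_{j+1},x_j)$ contains exactly one $w_j$ with $T(w_j)=(-1)^jT(-w_j)$. Moreover the numbers $(w_j-w_j^{-1})^2$, for $j$ odd and $j$ even respectively, are all the zeros of $\Pf$ and of $\Pv$.

\emph{The edge.} Puncture the plane at the midpoint of $e$, and bend $e$ so that the puncture lies in $F$. Give a path $p$ with ends in $\{o,o'\}$ the weight $t^{|p|+1}w^n$, where $n\pi$ is the angle it sweeps around the puncture.

In $X\setminus e$, the total weights form a $2\times2$ matrix with eigenvectors $(1,\pm1)$ and eigenvalues $g_e(\pm w)$. Define $n_0,n_1$ by $n_0\pm n_1=1/g_e(\pm w)$. In $X$, the total weights then form the matrix
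\[\mathbf G=\begin{pmatrix}n_0&n_1-w\\n_1-w^{-1}&n_0\end{pmatrix}^{-1}.\]
Write $T_\pm=T(\pm w)$, $a=n_0-n_1+w^{-1}$ and $b=n_0+n_1-w^{-1}$. Then $T_+=1+y/a$ and $T_-=1-y/b$, and $\det\mathbf G^{-1}=ab(T_++T_-)/2$. Hence
\begin{equation}\label{eq:G}
\mathbf G_{oo}=\frac{T_+-T_-}{y(T_++T_-)},\qquad
\mathbf G_{o'o}=\frac{2-T_+-T_-}{y(T_++T_-)}.
\end{equation}

\emph{The face.} Close a path from $o'$ to $o$ with the edge $e$. If the resulting circuit winds $n$ times around $F$, the image of the path in $X_F$ winds $nm-1$ times. Therefore
\[\mathbf G_{oo}=\frac1m\sum_{u^m=w^2}g_F(u),\qquad w\mathbf G_{o'o}=\frac1m\sum_{u^m=w^2}u\,g_F(u).\]
For $w>0$, only the term $u=w^\gamma$ can have a pole, by~\eqref{eq:poles}. So $\mathbf G_{o'o}-w^{-\beta}\mathbf G_{oo}$ has no positive pole. At $w_j$ with $j$ odd we have $T_-=-T_+$, and~\eqref{eq:G} forces $T_+=w_j^\beta$.

\emph{The vertex.} Number the neighbours of $o$ clockwise from $0$ to $d-1$, starting at $o'$. Consider a path in $X\setminus o$ from neighbour $i$ to neighbour $i'$, whose image in $X_o$ winds $n$ times. Closed through $o$, it winds $(n-i+i')/d$ times around $F$. With $s(v)=1+v+\dots+v^{d-1}$, cutting paths at their visits to $o$ gives
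\[\frac1{\mathbf G_{oo}}=\frac1t-\frac1d\sum_{v^d=w^2}s(v)s(1/v)g_o(v),\qquad
\frac{w\mathbf G_{o'o}}{\mathbf G_{oo}}=\frac1d\sum_{v^d=w^2}s(v)g_o(v).\]
Only the term $v=w^\alpha$ can have a pole, and $w\,s(w^{-\alpha})=y/(1-w^{-\alpha})$. So $(1-w^{-\alpha}+y\mathbf G_{o'o})/\mathbf G_{oo}$ has no pole in $(0,1)$. At $w_j$ with $j$ even we have $\mathbf G_{oo}=0$ and $y\mathbf G_{o'o}=1/T_+-1$. Therefore $T_+=w_j^\alpha$, and~\eqref{eq:main} is proved.

Finally let $w\to1$ in~\eqref{eq:G}. There $\mathbf G_{oo}=tG$ and $G=1+d\,\mathbf G_{o'o}$, so
\begin{equation}\label{eq:nu}
tG=\frac{\nu_+-\nu_-}4,\qquad G=1-d\,\frac{\nu_++\nu_-}4,\qquad\text{where }\nu_\pm=\frac{d}{dw}T(\pm w)\Big|_{w=1}.
\end{equation}
Since $\nu_\pm=\pm\sum2\epsilon_jx_j/(1\pm x_j)$, this is~\eqref{eq:param}.
\end{proof}

\section{Continuation: The space of solutions}
We now let finitely many of the $x_j$ and $w_j$ become complex. We write $w_j=e^{i\theta_j}$, and read $w_j^\lambda$ as $e^{i\lambda\theta_j}$.

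\begin{defn}
A \emph{solution} consists of a function $f$, up to a scalar, and of \emph{nodes} $\theta_1,\theta_2,\ldots\in\C$, each up to sign, with the following properties.
\begin{enumerate}
\item[(S1)] For large even $J$ we have $f=w^{-J/2}P_J(w)\prod_{j>J}(1+x_jw^{\epsilon_j})$, where $\sum|x_j|<\infty$ and $P_J$ is a polynomial of degree $J$ with $P_J(0)\ne0$.
\item[(S2)] The zeros of the functions $\Pf$ and $\Pv$ of~\eqref{eq:Phi}, with multiplicity, are the numbers $-4\sin^2\theta_j$, for $j$ odd and $j$ even respectively.
\item[(S3)] The even entire function $\big(f(e^{i\theta})e^{-i\lambda_j\theta/2}-f(e^{-i\theta})e^{i\lambda_j\theta/2}\big)/\theta$ vanishes at $\theta_j$.
\end{enumerate}
For large $j$ write $x_j=e^{-\tau_j}$ and $\theta_j=i\sigma_j$. The \emph{gaps} are $a_j=\sigma_j-\tau_j$ and $b_j=\tau_{j+1}-\sigma_j$. A solution is \emph{real} if $f$ and the $\theta_j^2$ are real. It is \emph{regular} if moreover the $\tau_j,\sigma_j$ are real for large $j$ and the gaps tend to $+\infty$.
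\end{defn}

If $\Pf(y^2)$ and $y\Pv(y^2)$ have no common zero, then (S2) and (S3) imply~\eqref{eq:main}. Positive solutions are solutions, by the discussion following~\eqref{eq:Phi}. We call $(P_J,\theta_1^2,\dots,\theta_J^2,\tau_{J+1})$ the \emph{head}.

\begin{lem}\label{lem:chart}
Near a regular solution, and for $J$ large, the equations~\eqref{eq:main} with $j>J$ determine all the gaps as holomorphic functions of the head. The solution is unique among those whose gaps, for $j>J$, have large real part. The same holds for $J=0$ when $\Re\tau_1$ is large.
\end{lem}
\begin{proof}
Let $T_J=w^{-J}P_J(w)/P_J(1/w)$. Put $q_{ij}=w_j/x_i$ for $i\le j$, and $q_{ij}=x_i/w_j$ for $i>j$. The logarithm of~\eqref{eq:main}, which is the form in which we extend it to complex values, reads
\[-\log T_J(0)+\sum_{J<i\le j}\epsilon_i(\sigma_j-\tau_i)-\lambda_j\sigma_j=\rho_j^+=\rho_j^-,\]
where
\[\rho_j^\pm=\log\frac{T_J(\pm w_j)}{T_J(0)}+\sum_{i>J}\epsilon_i\log\frac{1\pm x_iw_j}{1\pm q_{ij}}.\]
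Fix a large $L$, and work in the convex set $\mathcal D=\{\Re a_j\ge L+1,\ \Re b_j\ge L\}$. Choose $J$ so large that the gaps of the given solution exceed $2L$ for $j>J$, and that $|x_{J+1}|\sum|z|^{-1}<e^{-L}$, the sum being over the zeros and poles of $T_J$.

The equation $\rho_j^+=\rho_j^-$ takes the form $e^{-a_j}(1+R)=e^{-b_j}(1+R)$, where $R$ denotes various holomorphic terms of size $O(e^{-L})$. After subtracting consecutive equations, the system becomes
\begin{equation}\label{eq:gaps}
\begin{aligned}
b_j&=a_j+R,\\
\gamma a_{J+1}&=\beta\tau_{J+1}+\log T_J(0)+R,\\
\gamma a_j&=(\beta-\alpha)\sigma_{j-1}+\beta b_{j-1}+R&&(j>J+1\text{ odd}),\\
\alpha a_j&=(\beta-\alpha)\sigma_{j-1}+(1-\alpha)b_{j-1}+R&&(j\text{ even}).
\end{aligned}
\end{equation}
The right-hand sides define a self-map of $\mathcal D$, since $\beta/\gamma\ge3$ and $(1-\alpha)/\alpha\ge3$.

List the gaps in order as $g_1=a_{J+1},g_2=b_{J+1},\dots$. The linear part of the equation for $g_n$ involves only earlier gaps, with coefficients at most $d+m$. The derivative of its remainder with respect to $g_i$ is $O(e^{-L})$ for $i\le n$, and $O(e^{-L(i-n)})$ for $i>n$. For large $L$ the map is thus a contraction in the norm $\sup_n(4d+4m)^{-n}|g_n|$. Every solution of~\eqref{eq:gaps} in $\mathcal D$ has finite norm. The fixed point is therefore unique, and is a uniform limit of holomorphic functions of the head.
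\end{proof}

The remaining conditions are holomorphic in the head. This is clear for (S3). For (S2), it says that $\Pf$ and $\Pv$ are proportional to the canonical products over their prescribed zeros.

The complex solutions near a regular one therefore form a \emph{finite-dimensional analytic set}. Its germ does not depend on $J$, because increasing $J$ only adds coordinates that are holomorphic functions of the others. We denote the resulting analytic space by $\sol$. Formula~\eqref{eq:nu} defines $tG$ and $G$ on $\sol$, holomorphically where $f(\pm1)\ne0$.

\section{Positivity: Admissible solutions}
Fix $N\ge1$. Set $U=T$ and $\lambda'_j=\lambda_j$ if $N$ is even; set $U=w/T$ and $\lambda'_j=1-\lambda_j$ if $N$ is odd. Then~\eqref{eq:main} becomes
\begin{equation}\label{eq:U}
U(w_j)=(-1)^{j-N}U(-w_j)=w_j^{\lambda'_j}.
\end{equation}
Here $\lambda'_j\le1/4$ if $j-N$ is even, and $\lambda'_j\ge3/4$ otherwise. Write $\alpha'=\lambda'_2$ and $\beta'=\lambda'_1$.

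Suppose $f$ is real and has no zero on the unit circle. Define continuous odd \emph{phases} by
\[U(\pm e^{i\xi})=U(\pm1)e^{i\phi_\pm(\xi)},\qquad\mu=\frac{\phi_++\phi_-}2,\qquad\delta=\frac{\phi_+-\phi_-}2.\]
Up to a fixed sign, $\delta(\xi)$ is the argument of $\Phi(2i\sin\xi)$ modulo $\pi$. A node is \emph{circular} if $\theta_j$ is real. It is \emph{radial} if $\theta_j=i\sigma_j$ with $\sigma_j>0$, so that $0<w_j<1$.

\begin{defn}
A real solution is \emph{admissible of index $N$}, or belongs to $\adm_N$, if the following hold.
\begin{enumerate}
\item[(A1)] $f=w^{-\lfloor N/2\rfloor}P(w)\prod_{j>N}(1+x_jw^{\epsilon_j})$, where $P$ has $N$ roots, inside the unit circle if $N$ is even and outside if $N$ is odd. Thus $U=BU_0$, where $B$ is a Blaschke product of degree $N$ and
\[U_0=\prod_{j>N}\Big(\frac{1+x_jw}{1+x_j/w}\Big)^{\epsilon_{j-N}}.\]
\item[(A2)] The nodes $j>N$ are radial, with $1>x_{N+1}>w_{N+1}>x_{N+2}>\cdots$. The nodes $j<N$ are circular, with
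\[0<\theta_j-\tfrac\pi2\big(N-2\lceil j/2\rceil\big)<\tfrac\pi2.\]
Either node $N$ is radial and $w_N>x_{N+1}$, or $N$ is even and $0\le\theta_N<\pi/2$.
\item[(A3)] For circular nodes define $\xi_j\in[0,\pi/2)$ by $\sin^2\xi_j=\sin^2\theta_j$. Then $\dots<\xi_4<\xi_2<\xi_1<\xi_3<\cdots$. Rename these angles, in the same order,
\[(u_0<)\ u_1<u_2<\dots\ <\ \dots<v_{3/2}<v_{1/2}.\]
The $u_l$ come from even $j$ and the $v_l$ from odd $j$. All indices $l$ are less than $N/2$, and $u_0=\xi_N$ is present only if node $N$ is circular. We require
\begin{equation}\label{eq:phase}
\mu(u_l)=\alpha\pi l+\alpha'u_l,\qquad
\mu(v_l)=\frac{\pi N}2-\gamma\pi l-\beta'\Big(\frac\pi2-v_l\Big).
\end{equation}
\end{enumerate}
\end{defn}

If $\theta_N=0$, equation~\eqref{eq:U} for $j=N$ means $\phi'_\pm(0)=\alpha$. Note that $\mu(\pi/2)=\pi N/2$. By (S2), we have $\delta\in\pi\Z$ exactly at the \emph{vertex points} $\xi\equiv0,\pm u_l\pmod\pi$, and $\delta\in\pi/2+\pi\Z$ exactly at the \emph{face points} $\xi\equiv\pm v_l$.

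Substituting (A2) in $U(w_j)U(-w_j)=(-1)^{j-N}w_j^{2\lambda'_j}$ shows that
\begin{equation}\label{eq:modpi}
\text{the equalities~\eqref{eq:phase} automatically hold modulo }\pi.
\end{equation}
Hence admissibility is an open condition on real solutions. (A multiple root $-x_j$ of $f$ does no harm. The function $U(-w)$ changes sign between consecutive radial nodes, so a real root persists there.)

Suppose that node $N$ is radial and that $B$ has a single zero $c$. Equation~\eqref{eq:U} and $0<U_0(w_N)<1<U_0(-w_N)$ give $B(w_N)>B(-w_N)>0$. Therefore
\begin{equation}\label{eq:single}
c<-w_N.
\end{equation}
In particular, $\adm_1$ is the set of positive solutions.

\subsection{A priori bounds}
\begin{lem}\label{lem:bounds}
The following hold on $\adm_N$.
\begin{enumerate}
\item[(a)] $x_{N+1}<1/3$.
\item[(b)] $\sigma_j\ge c_N3^{j/2}$ for $j>N$, where $c_N>0$ depends only on $N$.
\item[(c)] On each of the intervals $[0,\max u_l]$ and $[\min v_l,v_{1/2}]$, the phase $\delta$ stays within $4/3<\pi/2$ of its value at the ends.
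\item[(d)] If $N$ is even, the zeros of $B$ cannot all tend to $\pm1$.
\end{enumerate}
\end{lem}
\begin{proof}
Use the coordinate $p=(1-w)/(1+w)$, and let $z_i$ be the zeros of $B$ in this coordinate. Put $s_j=p(x_j)$ and $\Sigma=[s_{N+1},s_{N+2}]\cup[s_{N+3},s_{N+4}]\cup\cdots$. For $w=e^{-\sigma}$ we have $\sigma=2\artanh p$, and
\begin{equation}\label{eq:radial}
-\log|B|=\sum_i\artanh\frac{2p\Re z_i}{p^2+|z_i|^2},\qquad
-\log U_0=\int_\Sigma\frac{2p\,ds}{1-p^2s^2}.
\end{equation}
For $0\le\xi\le\pi/2$ put $\omega=\tan(\xi/2)$. The contribution of $B$ to $\phi_+$, and those of $U_0$ to $\phi_+$ and $\phi_-$, are
\begin{equation}\label{eq:circ}
\sum_i\arg\big(|z_i|^2-\omega^2+2i\omega\Re z_i\big),\qquad
\int_\Sigma\frac{2\omega\,ds}{1+\omega^2s^2},\qquad
-\int_\Sigma\frac{2\omega\,ds}{\omega^2+s^2}.
\end{equation}

(a) Suppose $s_{N+1}\le1/2$. Let $p_0=p(w_N)$ if node $N$ is radial, and $p_0=0$ otherwise. Put $K=\sum\Re z_i/(p_0^2+|z_i|^2)$.

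In the radial case, \eqref{eq:U} and~\eqref{eq:radial} give $K+|\Sigma|\le\artanh(p_0)/(4p_0)\le0.275$.

In the circular case, the first two terms of~\eqref{eq:circ} at $u_0$ equal $\kappa_1u_0$ and $\kappa_2u_0$, with $\kappa_1+\kappa_2\le1/4$. They are at least $\arctan(2\omega K)$ and $|\Sigma|\sin u_0$. Hence $K\le\kappa_1$ and $|\Sigma|\le\pi\kappa_2/2$. If $u_0=0$, the same follows by taking derivatives.

In both cases $|\Sigma|\le0.4$ and $K+0.6|\Sigma|\le0.275$. At $w_{N+1}$ we then have $p_0<p<0.9$, so $2p\ge0.6\sigma$. By~\eqref{eq:radial} and the convexity of $\artanh$,
\[-\log|U|\le K\sigma+\sigma-2p(1-|\Sigma|)\le0.675\,\sigma.\]
This contradicts $\lambda'_{N+1}\ge3/4$.

(b) Let $\ell(\sigma)=-\log|U(e^{-\sigma})|$. The factor $U_0$ contributes between $0$ and $1$ to $\ell'$. If $B$ has no zero or critical point on $[w_{j+2},w_j]$, then $\ell$ or $\sigma-\ell$ is non-decreasing there. At successive nodes, $\ell/\sigma$ is alternately at most $1/4$ and at least $3/4$. Hence $\sigma_{j+2}\ge3\sigma_j$. This holds for all but at most $6N$ values of $j>N$, and $\sigma_{N+1}>\log3$.

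(c) We now know that $\Sigma\subset[1/2,1]$. So the second term of~\eqref{eq:circ} is increasing and at most $\xi/2$, and the third lies in $[-\log2,0]$. Thus $\phi_+$ increases on $[0,\pi/2]$, while $\phi_-$ never decreases by more than $\log2$.

Between consecutive points of the same kind, $\phi_+$ and $\phi_-$ gain the same amount, which is at most $5\pi/8$ by~\eqref{eq:phase}. So $2\delta$ moves by at most $5\pi/8+\log2<8/3$.

(d) At $v=v_{1/2}=\theta_{N-1}$, equations~\eqref{eq:U} and~\eqref{eq:phase} give $\phi_\pm(v)=\beta v+\pi n_\pm$, with integers satisfying $n_++n_-=N-1$. Suppose that $r_\pm$ zeros tend to $\pm1$, with $r_++r_-=N$. Then~\eqref{eq:circ}, and its analogue for $B(-w)$, give $\phi_\pm(v)\le\pi r_\pm+(\frac12+o(1))v$. Since $\beta\ge3/4$, we get $n_\pm\le r_\pm-1$, a contradiction.
\end{proof}

We also record from~\eqref{eq:circ} that the contribution of $U_0$ to $\mu$ is non-positive on $[0,\pi/2]$, and vanishes at $\pi/2$.

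\subsection{Degenerations}
Consider a sequence in $\adm_N$; we pass to subsequences freely. We may assume that the zeros of $B$, the $x_j$ and the $w_j$ converge. By Lemma~\ref{lem:bounds}(a,b), after normalization $\Phi$ has a limit $\Phi^*\not\equiv0$, and $U$ has a limit $U^*=B^*U_0^*$. Observe that
\begin{equation}\label{eq:parity}
\text{if $\Phi^*$ is even or odd and $\deg B^*\le1$, then }U^*=\pm w^{\deg B^*}.
\end{equation}
Indeed $|U_0|\le1$ on the right half-disk, by the integral in~\eqref{eq:radial}. If $U^*(-w)=\pm U^*(w)$, then $U^*$ is bounded in the disk. It is therefore a Blaschke product, whose degree is its winding number $\deg B^*$.

Assume now that some zero of $B$ tends to the circle. Write the zeros as $\pm e^{i\zeta}$. Let $\eta\to0$ be the least value of $\Im\zeta$, attained at a point with $\Re\zeta\in[0,\pi/2]$. If this real part is within $O(\eta)$ of $0$ or of $\pi/2$, let $\xi_0$ be that endpoint; otherwise let $\xi_0=\Re\zeta$. The \emph{window} consists of the points within $O(\eta)$ of $\xi_0$. Let $r\ge1$ be the number of zeros in it.

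Rescale by $\xi=\xi_0+\eta z$. The functions $U(\pm e^{i\xi})/U(\pm e^{i\xi_0})$ converge to Blaschke products $B_\pm(z)$ of the upper half-plane, of total degree $r$. No zero cancels against a pole, by the choice of $\eta$. In the limit, $\mu$ is strictly increasing, its total increase is $\pi r$, and $|d\delta|\le d\mu$. The phase $\delta$ has the same limit $\delta_\infty$, modulo $\pi$, at both ends of the window.

Up to a positive factor, $\Phi(2i\sin\xi)$ converges to a polynomial $Q(z)$ of degree $r$ with no real zero. We write $\Re Q$ and $\Im Q$ for its coefficient-wise real and imaginary parts.

\begin{lem}\label{lem:window}
Either $\xi_0=0$ and $r$ is odd, or $\xi_0=\pi/2$ and $r$ is even. Moreover $N\in\{r,r+1\}$ and $\deg B^*=N-r$.
\end{lem}
\begin{proof}
If $\xi_0=0$, node $N$ is not in the window. Indeed $U(w_N)U(-w_N)=w_N^{2\lambda'_N}$, whereas in the window both $\mu(\xi)/\xi$ and $-\sigma^{-1}\log|U(e^{-\sigma})U(-e^{-\sigma})|$ are at least $c/\eta$.

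Apply Hurwitz's theorem to $\Im Q$ and $\Re Q$. The window contains exactly $r$ vertex points if $\delta_\infty\not\equiv0$, and exactly $r$ face points if $\delta_\infty\not\equiv\pi/2$.

\emph{Case $\delta_\infty\equiv\pi/2$.} The window meets the interval spanned by $0$ and the $\pm u_l$. By Lemma~\ref{lem:bounds}(c) it contains that whole interval. So $\xi_0=0$ and $r=2\lfloor(N-1)/2\rfloor+1$.

\emph{Case $\delta_\infty\equiv0$.} In the same way, the window contains all the $v_l$. If $\xi_0=\pi/2$, then $r=2\lfloor N/2\rfloor$.

Otherwise, $\delta$ changes by at least $\pi/2$ in the part of the window to the right of $v_{1/2}$. So $\mu(\pi/2)-\mu(v_{1/2})\ge\pi/2-o(1)$. By~\eqref{eq:phase}, this difference is at most $\gamma\pi$ if $N$ is odd, and equals $\pi/2-\beta v_{1/2}$ if $N$ is even. Hence $N$ is even and $\xi_0\to0$. The window and its mirror image then contain all $N$ zeros, contradicting Lemma~\ref{lem:bounds}(d).

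\emph{Remaining case.} Here $\xi_0\ne0$, because $\delta$ is odd. The window contains $r$ points of each kind. If $\xi_0=\pi/2$, it contains all the $v_l$, and $r=2\lfloor N/2\rfloor$.

Otherwise it contains the last $r$ of the $u_l$ and the first $r$ of the $v_l$. Put $\varrho=N/2-r$. The extreme points $u,v$ in the window are $u_\varrho,v_{\varrho+1/2}$ if $N$ is even, and $u_{\varrho+1/2},v_\varrho$ if $N$ is odd; in particular $\varrho\ge0$. In the part of the window outside $[u,v]$, the variation of $\delta$ is at least $\pi/2$. Therefore
\[\mu(v)-\mu(u)+\pi/2-\pi r\le o(1).\]
By~\eqref{eq:phase}, the left-hand side equals, up to $o(1)$,
\[(\beta-\alpha)(\pi\varrho+\xi_0)\quad(N\text{ even}),\qquad
(\beta-\alpha)(\pi\varrho+\pi/2-\xi_0)\quad(N\text{ odd}).\]
For odd $N$ this is impossible, since $\varrho\ge1/2$. For even $N$ it gives $r=N/2$ and $\xi_0\to0$, which again contradicts Lemma~\ref{lem:bounds}(d).

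Finally, if $N=r+1$, the remaining zero is real. For even $N$ it cannot tend to $\pm1$, by Lemma~\ref{lem:bounds}(d). For odd $N$ it would be alone in a second window, centred at $0$ and taken at its own scale. The first case, applied to that window, would give $N=1$.
\end{proof}

\begin{lem}\label{lem:nodes}
In this situation $\Phi^*$ is neither even nor odd. The nodes tending to $\pm\xi_0$ modulo $\pi$ are exactly those with $j\le r$. They lie in the window, at distinct non-zero positions, with one exception: if $\xi_0=0$, then $|\theta_r|^2\asymp\eta$.

At the vertex and face points that come from the non-exceptional nodes, $|\mu-\mu(\xi_0)|$ tends respectively to
\begin{equation}\label{eq:wall}
\begin{array}{llll}
\alpha\pi l,&\pi r/2-\gamma\pi l&(l=1,\dots,k)&\text{if }r=2k+1,\\[2pt]
\pi r/2-\alpha\pi l,&\gamma\pi l&(l=\frac12,\dots,k-\frac12)&\text{if }r=2k.
\end{array}
\end{equation}
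\end{lem}
\begin{proof}
We first show that the nodes $j\le r$ tend to $\xi_0$. Suppose $\Phi^*$ is neither even nor odd. If $r=2k$, both $\Pf^*$ and $\Pv^*$ vanish to order at least $k$ at $-4$. If $r=2k+1$, then $\Pf^*$ vanishes to order at least $k+1$ at $0$, and $\Pv^*$ to order exactly $k$. The claim follows from (S2), the order in (A3) and Lemma~\ref{lem:bounds}(a). So does the fact that no other node tends to $\xi_0$.

Suppose instead that $\Phi^*$ is even or odd, so that $U^*=\pm w^{N-r}$.
\begin{itemize}
\item If $N=r$, then $U^*$ is constant. Since $U_0(w_N)\ge1/2$ when node $N$ is radial, the equation $U(w_N)=w_N^{\lambda'_N}$ forces that node to tend to $\xi_0$. For even $r$, the other nodes follow by their order. For odd $r$, we have $\mu\to\pi r/2$ on $(0,\pi/2]$, while $\mu(v_l)\le\pi(r-\gamma)/2$. So $v_l\to0$.
\item If $N=r+1$, then away from $\xi_0$ we have $\mu\to\xi$ for even $r$, and $\mu\to\pi r/2+\xi$ for odd $r$. Now~\eqref{eq:phase} forces $u_1\to\pi/2$ in the first case, and $v_{1/2}\to0$ in the second.
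\end{itemize}

Taking limits in~\eqref{eq:phase} now gives~\eqref{eq:wall}, for both values of $N$. These limits are distinct and lie strictly between $0$ and $\pi r/2$. So the corresponding points lie in the window, at distinct non-zero positions.

If $r$ is even, $\Re Q$ and $\Im Q$ thus both have degree $r$. Then $\delta_\infty\notin\frac\pi2\Z$, so $\Phi^*$ is neither even nor odd.

If $r$ is odd, the even polynomial $\Re Q$ has degree exactly $r-1$, and node $r$ lies outside the window. At infinity, $B_\pm=\mathrm{const}\cdot\exp(-i\kappa_\pm/z+O(z^{-2}))$ with $\kappa_\pm\ge0$. The degree of $\Re Q$ gives $\kappa_+\ne\kappa_-$. If $U^*=\pm w^{N-r}$, then~\eqref{eq:U} at node $r$ would give, for both signs,
\[\lambda'_r=N-r-(\kappa_\pm+o(1))\,\eta/\theta_r^2+o(1).\]
This is impossible, since $\lambda'_r\ne N-r$. So $\Phi^*$ is neither even nor odd.

In particular $\Pf^*\not\equiv0$. Hence $\eta^r\asymp|f(1)f(-1)|=|\Pf(0)|\asymp\eta^{r-1}|\theta_r|^2$.
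\end{proof}

\begin{prop}\label{prop:compact}
Admissible solutions are regular. Every sequence in $\adm_N$ has a subsequence that does one of the following:
\begin{enumerate}
\item it converges in $\sol$ to a point of $\adm_N$;
\item it converges in $\sol$ to a regular solution with $r$ roots on the unit circle, as in Lemmas~\ref{lem:window} and~\ref{lem:nodes}; we call such a limit a \emph{wall of rank $r$};
\item $N=1$, $x_1\to0$, and all the gaps tend uniformly to infinity.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose first that $\Phi^*$ is even or odd. By Lemma~\ref{lem:nodes}, no zero of $B$ tends to the circle. The limit of $\delta$ is then continuous with values in $\frac\pi2\Z$, so it vanishes. There is thus no face point, and $N=1$. By~\eqref{eq:parity} we have $U^*=w$. This forces $w_1\to0$, and then $x_1\to0$.

Assume now that $\Phi^*$ is neither even nor odd. We claim that no $w_n$ tends to $0$. Otherwise take the least such $n$. Then $\Phi^*$ is a polynomial of degree at most $n$, and $\Pf^*\Pv^*$ has $n-1$ zeros. So the degree is exactly $n$. This means that $B^*(0)\ne0$ and that $x_{N+1},\dots,x_n$ stay away from $0$. Since $w_n>x_{n+1}$, it follows that $|U(w_n)|\asymp1$ or $|U(w_n)|\asymp w_n$. This contradicts~\eqref{eq:U}.

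Next, $B^*(0)\ne0$, since otherwise $|U^*(w)|\le w$ on $(0,1)$. Consecutive radial nodes have distinct limits, because their exponents differ. Hence $\Pf^*$ and $\Pv^*$ have no common positive zero, and the interlacing with the $x_j$ stays strict.

If no zero of $B$ tends to the circle, then $\Phi^*$ does not vanish on $[-2i,2i]$ and the phases converge uniformly. Then~\eqref{eq:phase} keeps the other inequalities of (A2) and (A3) strict as well.

It remains to bound the gaps. For large $\sigma$, uniformly along the sequence,
\[-\log|U(e^{-\sigma})|=\sum_{i>N,\ \tau_i<\sigma}\epsilon_{i-N}(\sigma-\tau_i)+O(1).\]
So the last two lines of~\eqref{eq:gaps} hold with $R=O(1)$, and $a_j\ge2\sigma_{j-1}-O(1)$.

The equation $|T(w_j)|=|T(-w_j)|$ says that $\sum_i\epsilon_i\artanh q_{ij}=O(w_j)$. The terms other than $q_{j+1,j}=e^{-b_j}$ have sum $O(e^{-a_j}+e^{-a_{j+1}})$. Therefore $a_j,b_j\to\infty$ uniformly along the sequence, and Lemma~\ref{lem:chart} gives convergence in $\sol$. Applied to a constant sequence, this proves regularity. When $N=1$ and $x_1\to0$, the same estimates hold with $J=0$ for all $j\ge1$.
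\end{proof}

\subsection{Crossing a wall}
\begin{prop}\label{prop:cross}
Consider an analytic arc of real solutions, with parameter $h$. Suppose it lies in $\adm_N$ for $h>0$ and passes through a wall of rank $r$ at $h=0$. Then for small $h<0$ it lies in $\adm_r$ or in $\adm_{r+1}$.
\end{prop}
\begin{proof}
The sum of $\Im\zeta$ over the $r$ zeros near the circle is analytic in $h$. Hence $\eta\asymp h^n$ for an integer $n$. We rescale by $h^n$ instead of $\eta$.

Consider the symmetric functions of the numbers $(\zeta-\xi_0)/h^n$, for each of the two signs $\pm$. Consider also the quotients $(\theta_j(h)-\theta_j(0))/h^n$ for $j\le r$, taking $\theta_r^2/h^n$ instead for the exceptional node. All these are meromorphic in $h$ and bounded for $h>0$, so they are analytic. By Lemma~\ref{lem:nodes}, the quotients do not vanish at $h=0$.

If $N=r+1$, node $N$ is radial at the wall. The argument for~\eqref{eq:single} shows that the zero $c$ of $B^*$ satisfies $c<-w_N$. In all cases, the roots of $f$ off the circle are therefore simple, and they stay real.

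If $n$ is even, the zeros and nodes return to the side they came from. So (A1) and (A2) hold for $h<0$ with the same $N$.

If $n$ is odd, all $r$ zeros cross the circle. Each non-exceptional node $j\le r$ enters the adjacent interval of length $\pi/2$, and the exceptional node changes between circular and radial. If $N=r$, we absorb the factor containing $x_{N+1}$ into $P$. If $N=r+1$, we remove from $P$ the factor corresponding to $c$, and put $x_N=-c$. In this way (A1) and (A2) hold for the other index in $\{r,r+1\}$, and $U$ is replaced by $w/U$.

In both cases the rescaled positions of the points $\xi_j$ have the same limits as for $h>0$, so their order is preserved. The rescaled function $\mu-\mu(\xi_0)$ also has the same limit. Indeed this limit is odd, and for odd $n$ both its variable and its sign are reversed. The values~\eqref{eq:wall} are the same for $N=r$ and $N=r+1$. At an exceptional circular node we have $\mu\to\pi r/2$, as~\eqref{eq:phase} requires. So~\eqref{eq:phase} holds up to $o(1)$, and therefore exactly, by~\eqref{eq:modpi}.
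\end{proof}

\subsection{Walls of odd rank}
\begin{prop}\label{prop:pole}
As a wall of rank $2k+1$ is approached, $G$ tends to infinity, and $t$ tends to a non-zero limit with $|t|\le\min(1/d,\,Ce^{-ck})$.
\end{prop}
\begin{proof}
In this proof $\mu,\delta,u_l,v_l$ denote rescaled limits, indexed as in~\eqref{eq:wall}. Thus $0<u_1<\dots<u_k<v_k<\dots<v_1$, and
\[\tan\delta(z)=\delta'(0)\,z\prod_{l=1}^k\frac{1-z^2/u_l^2}{1-z^2/v_l^2},\qquad\delta'(0)\ne0.\]
By~\eqref{eq:nu} we have $|G|\asymp1/\eta$, and $d|t|\to|\delta'(0)|/\mu'(0)\le1$. We must show that this ratio is exponentially small for large $k$.

Put $D_\pm=(B_+\pm B_-)/2$, so that $D_-/D_+=i\tan\delta$. The zeros of $D_\pm$ are the face and vertex points, together with $\infty$ for $D_+$. So neither function vanishes in the upper half-plane, where both have modulus less than $1$. Let $H_\pm$ be the holomorphic function with real part $-\log|D_\pm|>0$ that is real on the imaginary axis.

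Let $S_+(z)$ be the sum of the harmonic measures, seen from $z$, of the intervals $[u_l,v_l]$. Define $S_-(z)$ likewise with their mirror images. Then
\[\Theta:=\frac1\pi\Im(H_--H_+)=\frac12-\frac{\arg z}\pi+S_+-S_-,\qquad|S_+-S_-|\le|\Theta|.\]

\emph{The zeros.} By~\eqref{eq:wall} and $|d\delta|\le d\mu$, we have $|\tan\delta|<1$ on $[-u_k,u_k]$, and $|\tan\delta|>1$ on the real axis outside $(-v_k,v_k)$. The level set $|\tan\delta|=1$ therefore joins $(u_k,v_k)$ to its mirror image through the upper half-plane. Along it, $\Theta$ passes from $k+\frac12$ to $-k-\frac12$. Where $\Theta$ equals an integer $j$, we have $D_-=\pm D_+$, which gives a zero $\zeta_j$ of $B_+B_-$. The points $\zeta_{-k},\dots,\zeta_k$ are all the zeros.

\emph{A non-tangential zero.} The increase of $\mu$ on an interval is $\pi$ times the sum of the harmonic measures of that interval, seen from the zeros. So~\eqref{eq:wall} gives
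\[\sum_j(S_++S_-)(\zeta_j)=k(2k+1)-(\alpha+\gamma)k(k+1).\]
Since $\sum|j|=k(k+1)$ and $\alpha+\gamma\le1/2$, we obtain
\[\sum_j\min(S_+,S_-)(\zeta_j)\ge k(k-1)/4.\]
Let $\vartheta_j\le\pi/2$ be the angle between $\zeta_j$ and the real axis. The $j$th term is at most $k\vartheta_j/\pi$, so $\sum\vartheta_j\ge\pi(k-1)/4$. For large $k$ there is thus a zero $\zeta=\zeta_j$ with $|j|>k/8$ and $\vartheta_j\ge\pi/20$.

By the Schwarz--Pick lemma, $|H_\pm(\zeta)|\asymp\Re H_\pm(\zeta)\asymp H_\pm(i|\zeta|)$, with absolute constants. At $\zeta$, the functions $H_+$ and $H_-$ have equal real parts, and their imaginary parts differ by $\pi j$. Therefore $|D_\pm(i|\zeta|)|\le e^{-ck}$.

\emph{Conclusion.} For $z>0$ we have
\[\Im H_-(z)=\pi/2+\pi\,\#\{l:u_l<z\}-\mu(z),\]
which is positive by~\eqref{eq:wall}. So $\Im H_-\ge0$ in the first quadrant. By the Cauchy--Riemann equations, $|D_-(is)|$ increases with $s$.

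Choose $s<|\zeta|$ with $D_+(is)=1/2$. Since $u_l<v_l$,
\[|\delta'(0)|\,s\le|\tan\delta(is)|\le2e^{-ck}.\]
On the other hand, Julia's lemma gives $1-B_\pm(is)\le s|B'_\pm(0)|$. Averaging over the two signs gives $\mu'(0)\,s\ge1/2$. Hence $|\delta'(0)|/\mu'(0)\le4e^{-ck}$.
\end{proof}

\section{Main Result: Proof of Theorem~\ref{thm:main}}
Lemma~\ref{lem:chart} with $J=0$ gives a holomorphic family parametrized by $\tau_1$. For real $\tau_1$ it consists of positive solutions, so (S2) holds identically in the family. By Proposition~\ref{prop:compact}, there are no other positive solutions with $x_1$ small. We call this real family the \emph{initial ray}. Along it, $\sol$ has dimension one.

Take the union of the one-dimensional irreducible components of $\sol$, and normalize it. The real points of the normalization form a real-analytic one-manifold without boundary, whose charts are Puiseux parametrizations. Let $\curve$ be the connected component containing the initial ray. The functions $t$ and $G$ given by~\eqref{eq:nu} are meromorphic along $\curve$.

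\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) On the initial ray $t\sim x_1$. By Proposition~\ref{prop:formula}, the pair $(t,G)$ lies on the graph of the Green function at uncountably many points of the ray. By analyticity it does so on the whole ray.

(3) We claim that $\curve$ consists of admissible solutions and isolated walls. The set of points of $\curve$ that have a punctured neighbourhood of admissible solutions is open and non-empty. Let $P$ lie in its closure.

The index is bounded near $P$, since $\theta_1$ determines it. By Proposition~\ref{prop:compact}, $P$ is admissible or a wall. The analytic function $\sin^22\theta_1$ vanishes at walls and not at admissible points, so walls are isolated on $\curve$. Away from walls, each $\adm_N$ is open and closed. So at least one side of $P$ is admissible. The other side is admissible too, by openness or by Proposition~\ref{prop:cross}. The claim follows, since $\curve$ is connected.

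Suppose the index were bounded on $\curve$. Normalization is a proper map, so by Proposition~\ref{prop:compact} the complement of the initial ray in $\curve$ would be compact. Then $\curve$ would be a connected one-manifold without boundary having exactly one end, which is impossible.

The index changes by at most one at each wall. So for every $k\ge0$ the curve passes from $\adm_{2k+1}$ to $\adm_{2k+2}$, and it does so through a wall of rank $2k+1$. Proposition~\ref{prop:pole} provides the values $t_k$.

Suppose now that $\sum_{i\le n}p_i(t)G^{(i)}(t)=0$, with polynomials $p_i$ and $p_n\not\equiv0$. By analytic continuation this identity holds along $\curve$. Solutions of a linear differential equation are bounded near every point where the leading coefficient is non-zero. So $p_n(t_k)=0$ for all $k$. But the $t_k$ are non-zero and tend to $0$, so infinitely many of them are distinct. This is a contradiction.

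(2) Follow $\curve$ from the initial ray, as long as $0<t<1/(d\|M\|)$. The series $g_e(w)$ converges for $|w|=1$ in this range. By analytic continuation, $T$ is still given by~\eqref{eq:T}, and $G$ is still the sum of the Green series. In particular $G$ is finite, so no wall has been met and we are in $\adm_1$.

Near a positive solution, $T$ determines the point of $\sol$. Hence $t$ is a local coordinate on $\curve$, and it increases. At the first wall we have $|t|\le1/d$, and $\|M\|<1$ because $X$ is non-amenable. So $t$ reaches $1/(d\|M\|)$ at a point of $\adm_1$, where $G$ is holomorphic on $\curve$. If $t$ were still a local coordinate there, the Green series would be regular at its radius of convergence. This contradicts Pringsheim's theorem.
\end{proof}

Corollary~\ref{cor:main} is the case $d=m=4g$.

\section{Computations: Surface groups}
The following checks are not used in the proofs. For $\Gamma_2$ we have $d=m=8$, and the exponents $L_j$ are $1,7,41,239,1393,\dots$. The series~\eqref{eq:param} thus converge doubly exponentially.

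Keep only $x_1$, $x_2$ and the equations at $w_1$. The truncated system can be solved rationally. With $z=w_1^{1/4}$, one finds
\[tG\approx\frac{z(1-z^6)(1+z^8)^2}{(1-z^2)(1-z^8)(1-z^{14})},\qquad
G\approx1+\frac{8z^2(1-z^{12})(1+z^8)}{(1-z^2)(1-z^8)(1-z^{14})}.\]
Lagrange inversion gives
\[4214946994935248\]
as the coefficient of $t^{24}$. This is the value of $W_{24}$ that Gou\"ezel obtained by exact enumeration~\cite{gnum}.

The first critical point of $t$ is at $z\approx0.3738$, where $1/(8t)\approx0.662812$. We have not certified the truncation error in this number. It lies between the bounds of Gou\"ezel and Nagnibeda, and agrees with the value of $\|M\|$ extrapolated in~\cite{gnum}.

\subsection{The first singularities}
For $k=0$ and $k=1$, the conditions~\eqref{eq:wall} can be solved by hand. They give
\[\frac1{|t_0|}=d,\qquad\frac1{|t_1|}=d\Big(\frac{2\cos^2(\pi/m)}{\sin^2(\pi/d)}-1\Big)=d\cosh\ell,\]
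where $\ell$ is the hyperbolic length of an edge. For $\Gamma_2$ these numbers are $8$ and $40+32\sqrt2$.

They are the eigenvalues of the adjacency operator on the constants and on the coordinate functions of the hyperboloid model. The $t_k$ thus appear to be discrete counterparts of the resonances of the hyperbolic plane, which correspond to the finite-dimensional representations of $\mathrm{PSL}_2(\mathbb R)$.

\begin{thebibliography}{99}
\bibitem{aer} M. Aggarwal, M. Elder and A. Rechnitzer, \emph{On groups with D-finite cogrowth series}, arXiv:2605.12793.
\bibitem{cactus} L. Bartholdi, \emph{Cactus trees and lower bounds on the spectral radius of vertex-transitive graphs}, in Random walks and geometry, de Gruyter, 2004, 349--361.
\bibitem{bm} J. Bell and M. Mishna, \emph{On the complexity of the cogrowth sequence}, J. Comb. Algebra \textbf{4} (2020), 73--85.
\bibitem{bodart} C. Bodart, \emph{A virtually nilpotent group whose Green series is not D-finite}, arXiv:2409.13395.
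\bibitem{dancer} E. N. Dancer, \emph{Global structure of the solutions of non-linear real analytic eigenvalue problems}, Proc. London Math. Soc. \textbf{27} (1973).
\bibitem{dancer2} E. N. Dancer, \emph{Infinitely many turning points for some supercritical problems}, Ann. Mat. Pura Appl. \textbf{178} (2000).
\bibitem{gp} S. Garrabrant and I. Pak, \emph{Words in linear groups, random walks, automata and P-recursiveness}, J. Comb. Algebra \textbf{1} (2017), 127--144.
\bibitem{gllt} S. Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. \textbf{27} (2014); arXiv:1209.3217.
\bibitem{gnum} S. Gou\"ezel, \emph{A numerical lower bound for the spectral radius of random walks on surface groups}, Combin. Probab. Comput. \textbf{24} (2015); arXiv:1310.4265.
\bibitem{gl} S. Gou\"ezel and S. P. Lalley, \emph{Random walks on co-compact Fuchsian groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013); arXiv:1107.5591.
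\bibitem{kenyon} R. Kenyon, \emph{Spanning forests and the vector bundle Laplacian}, Ann. Probab. \textbf{39} (2011); arXiv:1001.4028.
\bibitem{kenyon2} R. Kenyon, \emph{Determinantal spanning forests on planar graphs}, arXiv:1702.03802.
\bibitem{kouksov} D. Kouksov, \emph{On rationality of the cogrowth series}, Proc. Amer. Math. Soc. \textbf{126} (1998).
\bibitem{nagnibeda} T. Nagnibeda, \emph{An upper bound for the spectral radius of a random walk on surface groups}, Zap. Nauchn. Sem. POMI \textbf{240} (1997).
\end{thebibliography}
\end{document}
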